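\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathbb{W}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\hk}{{\hat\kappa}}
\newcommand{\hg}{{\hat\gamma}}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\hcap}{hcap}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title{Duality of Schramm-Loewner Evolutions at a fixed time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\kappa>4$, we identify the law of the whole boundary of a chordal $\SLE_\kappa$ hull at a deterministic time in terms of $\SLE_\hk$, $\hk=16/\kappa$. This boundary is absolutely continuous with respect to $\SLE_\hk(\hk-2)$ if $\kappa>10$, and singular if $\kappa\leq10$. The hull determines its tip exactly when $\kappa\leq 10$.
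\end{abstract}

\section{Introduction}

When $\kappa>4$, the trace $\gamma$ of chordal $\SLE_\kappa$ in the upper half-plane $\H$ is not simple, and its hull $K_t$ has a nonempty interior. Duality, predicted by Duplantier, asserts that the boundary of the hull looks like an $\SLE_\hk$, where $\hk=16/\kappa$. Dub\'edat \cite{D09} and Zhan \cite{Z08,Z10} turned this prediction into exact identities in distribution. Their identities concern arcs observed at special random times, when the tip is on the real line.

At a deterministic time the tip lies in the bulk, on the very boundary that one wants to describe. We give an exact identity for this case. We then decide whether the boundary, tip included, is absolutely continuous with respect to an $\SLE_\hk$ curve.

Time is normalized by $\hcap K_t=2t$, and $b_t>0$ is the rightmost real point of $K_t$. By scaling, the law of $(K_t/b_t,\gamma_t/b_t)$ does not depend on $t$. This pair determines $(K_t,\gamma_t)$, since the capacity is known.

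For $s>0$, let $\hat\P_s$ be the law of the following curve $\hg$. It starts from $1$ as an $\SLE_\hk(\hk-2,-\frac\hk2)$ with force points $1^-$ and $0$. At time $s$ two more force points, with parameters $-\frac\hk2$ and $\frac{3\hk}2$, are inserted to the left and to the right of its tip. It is stopped when it hits $(-\infty,0)$. Its driving function therefore solves
\begin{equation}\label{sde}
dU_r=\sqrt\hk\,dB_r+\Big(\frac{\hk-2}{U_r-O_r}-\frac{\hk/2}{U_r-X_r}\Big)dr
+\ind_{r>s}\Big(\frac{-\hk/2}{U_r-V^-_r}+\frac{3\hk/2}{U_r-V^+_r}\Big)dr,
\end{equation}
where $O,X,V^\pm$ are the images of $1^-,0,\hg_s^\pm$ under the Loewner flow. Let $\hat K$ be the hull enclosed by $\hg$, and set
$$w_s=(U_s-X_s)^{-4/\kappa}(U_s-O_s)^{8/\kappa-1}.$$

\begin{Thm}\label{exact}
Let $\kappa>4$. There is a constant $c\in(0,\infty)$ such that, for all $t>0$ and all measurable $F\geq0$,
$$\E\big[F(K_t/b_t,\gamma_t/b_t)\big]=c\int_0^\infty\hat\E_s\Big[\frac{w_s}{\hcap\hat K}\,F(\hat K,\hg_s)\Big]ds.$$
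\end{Thm}

The parts of $\hg$ before and after $s$ are the right and left boundaries of the hull. The hull alone does not display the value of $s$, and one may ask whether the inserted force points leave a visible mark. Let $\hat\mu$ be the integral, against Lebesgue measure $da$ on $(-\infty,0)$, of the law of $\SLE_\hk(\hk-2)$ from $1$ to $a$ with force point $1^-$.

\begin{Thm}\label{ten}
Fix $t>0$.
\begin{enumerate}
\item If $\kappa>10$, the law of the boundary of $K_t/b_t$ in $\H$ and the measure $\hat\mu$ are mutually absolutely continuous. Given $K_t$, the law of the tip charges every subarc of the boundary. In the capacity parameterization of the boundary, this conditional law has Hausdorff dimension
$$\frac{(\kappa-10)(\kappa+2)}{\kappa^2-64}.$$
\item If $4<\kappa\leq10$, the law of this boundary is singular with respect to every $\SLE_\hk(\underline\rho)$ started from $1$ with boundary force points. The tip $\gamma_t$ is a.s.\ a measurable function of $K_t$.
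\end{enumerate}
\end{Thm}

Here a measure has dimension $d$ if it is carried by a set of dimension $d$ and vanishes on sets of smaller dimension. We do not give closed forms for $c$ or for the density in the first case.

\begin{Cor}\label{markov}
For $\kappa>4$, the process of unmarked hulls $(K_t)_{t\geq0}$ is Markov if and only if $\kappa\leq10$.
\end{Cor}

Much is known away from the tip. Zhan \cite{Z10} showed that at a stopping time the boundary consists of at most two simple arcs issued from the tip, and that it is a crosscut when $\kappa\geq8$. Miller and Sheffield extended duality to general $\SLE_\kappa(\underline\rho)$ \cite{MS1} and to interior targets \cite{MS4}, by realizing boundaries as flow lines of a free field. Duality also holds for $\SLE$ loop measures \cite{ACSW,BJ}.

The closest earlier result at fixed times is in \cite{Z19}: $\SLE_\kappa$ stopped at a Lebesgue-typical time is, given its tip, an $\SLE_\kappa(-8)$. Together with \cite{MS4}, this represents the two sides of the hull as flow lines growing out of a prescribed tip. Theorem \ref{exact} instead runs one chordal Loewner chain along the whole boundary, which makes the comparison with $\hat\mu$ possible. To our knowledge, this identity and the transition at $\kappa=10$ are new.

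The proof of Theorem \ref{exact} starts from an infinite measure on $\SLE_\kappa$ traces that eventually leave the positive half-line. It is built from $\SLE_\kappa(\kappa-4)$ \cite{D05}, in the manner of the $\sigma$-finite measures of Najnudel, Roynette and Yor \cite{NRY}. Its right boundary is identified through one of Dub\'edat's commuting pairs \cite{D07,D09}. We then weight the trace so that it stops at a point of this boundary, and recognize the result by a Markov property.

Theorem \ref{ten} reduces to detecting a drift that starts at an unknown time. This is a non-Gaussian version of a problem of Davis and Monroe \cite{DM}, whose Gaussian case was completed in \cite{Y}. We use the truncated second moment method of multiplicative chaos, as in \cite{Ber}.

Section 2 lists the results we quote. The infinite measure is studied in Section 3, and Theorem \ref{exact} is proved in Section 4. Section 5 treats the detection problem. Theorem \ref{ten} is deduced in Section 6, and one technical lemma is left for Section 7.

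\section{Background on $\SLE_\kappa(\underline\rho)$}

An $\SLE_\kappa(\rho_1,\dots,\rho_n)$ \emph{from} $(x;z_1,\dots,z_n)$ starts at $x$ and has force points $z_i$. It is aimed at $\infty$ unless stated otherwise. The force points cut the two boundary arcs between $x$ and the target into intervals. The \emph{total force} $\bar\rho$ of an interval is the sum of the $\rho_i$ met on the way from $x$ to it. Moving the target across an interval replaces $\bar\rho$ with $\kappa-6-\bar\rho$, and preserves the law until the two targets are disconnected \cite{SW}. A superscript $\tau$ means stopping at $\tau$. We say \emph{equivalent} for mutually absolutely continuous.

\medskip\noindent{\bf (A) Boundary behaviour} (\cite{MS1}, Theorem 1.3 and Sections 2, 5, 7; any $\kappa>0$).
The process is unique in law and has a continuous trace until it hits an interval with $\bar\rho\leq-2$. If there is no such interval, the trace ends at its target. It is simple if $\kappa\leq4$. After time $0$ it does not touch an interval with $\bar\rho\geq\frac\kappa2-2$, nor the end of that interval nearer to $x$. An interval adjacent to $x$ with $-2<\bar\rho<\frac\kappa2-2$ is hit arbitrarily close to $x$. The trace cannot swallow a point of an interval with $-2<\bar\rho\leq\frac\kappa2-4$ without visiting it.

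\medskip\noindent{\bf (B) Free field coupling} (\cite{MS1}, Theorems 1.1, 1.2 and Sections 3, 6, 7).
From now on $\kappa>4$. Put $\lambda=\pi/\sqrt\hk$ and $\lambda'=\pi/\sqrt\kappa$, so that $\hk\lambda=4\lambda'$. A free field in $\H$ with piecewise constant boundary values determines a flow line and a counterflow line from each boundary point. The flow line is the $\SLE_\hk(\underline\rho)$ for which these values are $-\lambda(1+\bar\rho)$ on the left and $\lambda(1+\bar\rho)$ on the right. The counterflow line is the $\SLE_\kappa(\underline\rho)$ for which they are $\lambda'(1+\bar\rho)$ on the left and $-\lambda'(1+\bar\rho)$ on the right.

Given one line up to a stopping time, the field transported to $\H$ is a free field whose boundary values follow the same rule, with the force points at their current positions. Until it meets the first line, any other line of the field (or of the field plus a constant) is the corresponding line of this conditional field.

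Lines are determined locally by the field. Consequently, if two $\SLE_\hk(\underline\rho)$ have the same total forces on an open set $I\subset\R$ containing their common starting point, their laws are equivalent on the event that the trace is compact and meets $\R$ only in $I$.

\medskip\noindent{\bf (C) Duality at the target} (\cite{MS1}, Theorem 1.4).
Consider an $\SLE_\kappa(\underline\rho)$ from $x$ to $u$ with all total forces greater than $-2$, and at least $\frac\kappa2-2$ on the left arc next to $u$. Follow its left boundary from $u$ until it meets the left arc. This is an $\SLE_\hk(\underline\rho')$ from $u$ to $x$. An interval with total force $\bar\rho$ acquires the total force
$$\bar\rho'=\hk-4+\tfrac\hk4\bar\rho\ \ \text{on the left arc},\qquad \bar\rho'=\tfrac\hk2-2+\tfrac\hk4\bar\rho\ \ \text{on the right arc}.$$

\noindent{\bf (D) One-sided duality} (\cite{D09,Z08}; \cite{MS1}, Theorem 1.4 and Section 7; \cite{MS2}, Theorem 1.1).
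The right boundary of an $\SLE_\kappa(\kappa-4)$ from $(0;0^+)$, oriented from $0$, is an $\SLE_\hk(\frac\hk2-2)$ from $(0;0^-)$. Given this boundary, the trace is an $\SLE_\kappa(\frac\kappa2-4)$ from $(0;0^+)$ in the domain to its left.

\medskip\noindent{\bf (E) Conditioning on the endpoint} (\cite{Z10}, Section 2 and Corollary 3.1).
Let $o<u$. An $\SLE_\hk(-2)$ from $(u;o)$, stopped when it swallows $o$, ends at a point $a$ with a positive density on $(-\infty,o)$. Given $a$, it is an $\SLE_\hk(\hk-2)$ from $(u;o)$ aimed at $a$.

\section{Last exit and commutation}

\subsection{An infinite measure}

Let $\P$ be the law of $\SLE_\kappa$, with driving function $W$ and Loewner maps $g_t$. For $x>0$, let $Y^x_t=g_t(x)-W_t$, and let $\tau_x$ be the hitting time of $[x,\infty)$. Write $\mu^x$ for $\SLE_\kappa(\kappa-4)$ from $(0;x)$, and $b$ for the rightmost real point of a trace. Put $\nu=1-4/\kappa$.

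Up to a finite stopping time $\tau$, the density of $\mu^x$ with respect to $\P$ is $(Y^x_\tau/x)^\nu\ind_{\tau<\tau_x}$. Under $\mu^x$, $Y^x$ is a multiple of a transient Bessel process. For $y<x$ we have $0\leq Y^x_t-Y^y_t\leq x-y$ before $\tau_y$. So the bounded $\mu^x$-martingale $(Y^y_t/Y^x_t)^\nu\ind_{t<\tau_y}$ converges to $\ind_{b<y}$. Hence $y^\nu\mu^y$ is the restriction of $x^\nu\mu^x$ to $\{b<y\}$, and we may define
$$\Q=\lim_{x\nearrow\infty}\nu^{-1}x^\nu\mu^x .$$
Below, $\oplus$ is the concatenation of driving functions and $\theta_\tau$ is the shift by $\tau$, recentered at $0$. The measure $\P^\tau$ is restricted to $\{\tau<\infty\}$.

\begin{Lem}\label{Q}
\begin{enumerate}
\item For every stopping time $\tau$, the restriction of $\Q$ to $\{\tau<\infty\}$ is $\P^\tau\oplus\Q$.
\item We have $\Q=\int_0^\infty b^{-4/\kappa}\Q_b\,db$, with $\Q_b$ the following probability measure. The trace is an $\SLE_\kappa(-4)$ from $(0;b)$ until it hits $b$, and its shift at that time is an independent $\SLE_\kappa(\kappa-4)$ from $(0;0^+)$.
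\end{enumerate}
\end{Lem}

\begin{proof}
1. On $\{\tau<\infty\}$, the measure $\nu^{-1}x^\nu\mu^x$ is obtained by running $\P^\tau$ on $\{\tau<\tau_x\}$ and continuing with $\Q$ restricted to $\{b<Y^x_\tau\}$. Let $x\to\infty$.

2. Since $\Q(b<x)=x^\nu/\nu$, the density of $b$ is $b^{-4/\kappa}$. By 1, on $\{\tau<\tau_y\}$ the mass of $\{b\in dy\}$ given $\gamma^\tau$ is $g'_\tau(y)(Y^y_\tau)^{-4/\kappa}dy$. This is the martingale that turns $\SLE_\kappa$ into $\SLE_\kappa(-4)$ from $(0;y)$, which gives the law before $\tau_b$.

Next, cut $(0,\infty)$ into intervals $[y,x)$ of length $2^{-n}$. By 1, given $\gamma^{\tau_y}$ and $\{y\leq b<x\}$, the shifted trace has law $\mu^z$ with $z=Y^x_{\tau_y}\leq2^{-n}$. As $n\to\infty$, $\tau_y$ increases to $\tau_b$ and $\mu^z$ converges to $\mu^{0^+}$.
\end{proof}

\subsection{The right boundary}

Let $x<o\leq u$, where $o=u$ stands for $u^-$. Let $\hg$ be an $\SLE_\hk(\hk-2,-\frac\hk2)$ from $(u;o,x)$. By (A), it is a simple curve to $\infty$ that does not return to $\R$. Given $\hg$, let $\gamma$ be an $\SLE_\kappa(\frac\kappa2-4)$ from $(x;o)$ in the domain to the left of $\hg$.

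\begin{Lem}\label{comm}
Until it hits $u$, $\gamma$ is an $\SLE_\kappa(\frac\kappa2-4,-\frac\kappa2)$ from $(x;o,u)$. Given this part of $\gamma$, the curve $\hg$ is an $\SLE_\hk(\frac\hk2-2)$ in the remaining domain, with its force point immediately to the left of $u$.
\end{Lem}

\begin{proof}
Take a free field $h$ with boundary values $\lambda'$, $-\lambda'$, $3\lambda'-2\lambda$, $3\lambda'$ on $(-\infty,x)$, $(x,o)$, $(o,u)$, $(u,\infty)$. Its counterflow line from $x$ is an $\SLE_\kappa(\frac\kappa2-4,-\frac\kappa2)$ from $(x;o,u)$. The field $h+\lambda-3\lambda'$ has boundary values $-\lambda(\frac\hk2-1)$, $-\lambda(\hk-1)$, $-\lambda$, $\lambda$. So its flow line from $u$ has the law of $\hg$.

By (B), given this flow line and until meeting it, the counterflow line is an $\SLE_\kappa(\frac\kappa2-4)$ from $(x;o)$ in the left domain. By (A), such a curve first meets the flow line at $u$. The two lines thus have the joint law of $\hg$ and of $\gamma$ stopped at $u$. This proves the first claim.

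Now condition on $\gamma^r$, on the event that $u$ has not been reached. By (B), the image of $\hg$ is an $\SLE_\hk(\hk-2,-\frac\hk2)$, with force points at the current image of $o$ and at $W_r$. As $r$ increases to the hitting time of $u$, both force points converge to the starting point. Their parameters add up to $\frac\hk2-2$, which gives the second claim.
\end{proof}

For a curve $\hg$ started from $b>0$, we keep the notation $U,O,X,w$ of the introduction, with $b^-$ in place of $1^-$. Its Loewner maps are $\hat g_s$.

\begin{Prop}\label{right}
Under $\Q_b$, the right boundary $\hg$ of $\gamma$ is an $\SLE_\hk(\hk-2,-\frac\hk2)$ from $(b;b^-,0)$, and $\gamma$ visits its points in order. Given $\hg^s$, the curve $\hat g_s(\gamma)$ is, until it reaches $U_s$, an $\SLE_\kappa(\frac\kappa2-4,-\frac\kappa2)$ from $(X_s;O_s,U_s)$.
\end{Prop}

\begin{proof}
Consider the pair of Lemma \ref{comm} with $x=0$ and $o=u=b$. The curve $\gamma$ is an $\SLE_\kappa(-4)$ until it hits $b$. Given that part, $\hg$ is an $\SLE_\hk(\frac\hk2-2)$, and the rest of $\gamma$ is an $\SLE_\kappa(\frac\kappa2-4)$ to the left of $\hg$. By (D), the rest of $\gamma$ is an $\SLE_\kappa(\kappa-4)$ with right boundary $\hg$. So $\gamma$ has law $\Q_b$.

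Given $\hg^s$, the image of the pair under $\hat g_s$ is the pair of Lemma \ref{comm} for $(x,o,u)=(X_s,O_s,U_s)$. The last assertion follows.
\end{proof}

\section{Duality at a fixed time}

Given $\hg^s$, consider an $\SLE_\kappa(\frac\kappa2-4,-\frac\kappa2-4)$ from $(X_s;O_s,U_s)$, stopped on reaching $U_s$. Let $\gamma^*$ be its preimage under $\hat g_s$. We view $\gamma^*$ as a Loewner curve in $\H$ from $0$, and write $\zeta$ for its lifetime.

When this process is aimed at $U_s$, its total forces are $0$ and $\kappa+2$ on the left arc, and $0$ and $\frac\kappa2-4$ on the right arc. By (A), it is bounded, visits all of $[O_s,U_s]$, and avoids $(U_s,\infty)$. Hence $\zeta<\infty$, the tip of $\gamma^*$ is $\hg_s$, and its right boundary is $\hg^s$. By (C), its left boundary is the preimage of an $\SLE_\hk(\underline\rho)$ from $U_s$. Aimed at $\infty$, the latter has total forces
$$-2,\quad\tfrac\hk2-2,\quad-\tfrac\hk2,\quad\tfrac{3\hk}2\qquad\text{on}\qquad(-\infty,X_s),\quad(X_s,O_s),\quad(O_s,U_s),\quad(U_s,\infty).$$
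These are the forces in \eqref{sde} after time $s$. Therefore, when $b=1$, \emph{the final hull and tip of $\gamma^*$ are distributed as $(\hat K,\hg_s)$ under $\hat\P_s$}, jointly with $\hg^s$.

Define a measure $\mc N$ on curves of finite lifetime by
\begin{equation}\label{N}
\mc N[G]=\Q[\Psi_G(\hg)],\qquad\Psi_G(\hg)=\int_0^\infty w_s\,\E\big[G(\gamma^*)\,\big|\,\hg^s\big]\,ds .
\end{equation}

\begin{Prop}\label{occupation}
There is $c_0\in(0,\infty)$ such that $\mc N=c_0\int_0^\infty\P^t\,dt$.
\end{Prop}

\begin{proof}
1. \emph{A change of measure.} Run an $\SLE_\kappa(\frac\kappa2-4,-\frac\kappa2)$ from $(X_s;O_s,U_s)$. Denote its Loewner maps by $\phi_v$, its driving function by $\tilde W$, and its force points by $\tilde O,\tilde U$. Until $U_s$ is reached, set
$$m_v=\phi_v'(U_s)^2\,(\tilde U_v-\tilde W_v)^{-4/\kappa}(\tilde U_v-\tilde O_v)^{8/\kappa-1}.$$
Then $m_0=w_s$. In the drift of $dm/m$, the coefficients of $(\tilde U-\tilde W)^{-2}$ and of $(\tilde U-\tilde W)^{-1}(\tilde O-\tilde W)^{-1}$ are respectively
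$$-4-\tfrac4\kappa\big(2-\tfrac\kappa2\big)+2\big(\tfrac4\kappa+1\big)=0,\qquad-\tfrac4\kappa\big(\tfrac\kappa2-4\big)-2\big(\tfrac8\kappa-1\big)=0.$$
So $m$ is a local martingale. Weighting by $m/m_0$ adds $-4/(\tilde W-\tilde U)$ to the drift of $\tilde W$. By Girsanov's theorem and Proposition \ref{right}, $m/w_s$ is the density of $\gamma^*$ with respect to $\gamma$ given $\hg^s$, at any stopping time, on the event that $\hg_s$ has not been reached.

\smallskip
2. \emph{The Markov property.} We claim that for every stopping time $\tau$,
\begin{equation}\label{NM}
\mc N|_{\{\tau<\zeta\}}=\P^\tau\oplus\mc N .
\end{equation}
Let $F\geq0$ be a function of the path up to $\tau$, and let $G\geq0$. Under $\Q$, let $s_0$ be the last parameter of $\hg$ visited by $\gamma^\tau$, with $s_0=0$ if there is none. By Step 1 and Fubini's theorem,
\begin{equation}\label{fub}
\mc N[F\cdot G\circ\theta_\tau;\tau<\zeta]=\Q\Big[F\,\ind_{\tau<\infty}\int_{s_0}^\infty m(s)\,\Gamma_s\,ds\Big].
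\end{equation}
Here $m(s)$ is the value of $m$ at the instant $v$ corresponding to $\tau$. The factor $\Gamma_s$ is the expectation of $G(\theta_\tau\gamma^*)$ given $\hg^s$ and given that $\gamma^*$ begins with $\gamma^\tau$.

The right boundary of $\theta_\tau\gamma$ is $\hg^\sharp=g_\tau(\hg_{(s_0,\infty)})-W_\tau$. We mark with $\sharp$ the quantities attached to it. In particular, $s^\sharp$ is its capacity parameter at the image of $\hg_s$. The maps $\phi_v\circ\hat g_s$ and $\hat g^\sharp_{s^\sharp}\circ(g_\tau-W_\tau)$ both uniformize $\H\setminus(K_\tau\cup\hg^s)$, with derivative $1$ at infinity. They differ by a translation. Hence, up to that translation,
$$(\tilde W_v,\tilde O_v,\tilde U_v)=(X^\sharp_{s^\sharp},O^\sharp_{s^\sharp},U^\sharp_{s^\sharp}).$$
The transformation rule for capacity (\cite{Law}, Section 4.6) gives $ds^\sharp=\phi_v'(U_s)^2ds$. Therefore
$$m(s)\,ds=w^\sharp_{s^\sharp}\,ds^\sharp .$$
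By the Markov property of $\SLE_\kappa(\underline\rho)$, $\Gamma_s$ is the expectation of $G$ for the curve $\gamma^*$ built from $\hg^\sharp$ at time $s^\sharp$. So the integral in \eqref{fub} equals $\Psi_G(\hg^\sharp)$. By Lemma \ref{Q}, the right-hand side of \eqref{fub} is $\P^\tau[F]\,\Q[\Psi_G]$. This proves \eqref{NM}.

\smallskip
3. \emph{Finiteness.} Let $c(x)=\mc N(\zeta\leq1,\,b\leq x)$. Since $U-X\geq U-O$, we have $w_s\leq(U_s-O_s)^{-\nu}$. For the same reason, the drift of $U-O$ is at least $\hk/(2(U-O))$. Thus $(U-O)/\sqrt\hk$ dominates a two-dimensional Bessel process from $0$, and $\Q_b[w_s]\leq Cs^{-\nu/2}$ uniformly in $b$. As $\zeta\geq s$, it follows that $c(x)<\infty$.

On $\{1<b\leq x\}$ we have $\tau_1<\zeta$, and the rightmost point of the path shifted by $\tau_1$ is at most $x$. So \eqref{NM} gives
$$c(x)\leq c(1)+\P(\tau_1<1)\,c(x).$$
Since $\P(\tau_1<1)<1$, $c(x)$ is bounded. Thus $\mc N(\zeta\leq1)<\infty$.

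\smallskip
4. \emph{Conclusion.} Apply \eqref{NM} at deterministic times $r$. The law of $\zeta$ is nonzero, locally finite and invariant under shifts, so it is $c_0\,dt$ with $0<c_0<\infty$. Moreover, given $\zeta=t$, the path up to any rational $r<t$ has law $\P^r$. By continuity, the whole path has law $\P^t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Integrate $F(K_\zeta/b,\gamma_\zeta/b)\ind_{b\leq1}$ against both sides of Proposition \ref{occupation}. By scaling, the right-hand side gives
$$c_0\,\E\big[b_1^{-2}F(K_1/b_1,\gamma_1/b_1)\big],\qquad\text{where }b_1^{-2}=\tfrac12\hcap(K_1/b_1).$$
A dilation by $b$ multiplies $w_s\,ds$ by $b^{1+4/\kappa}$. By Lemma \ref{Q} and \eqref{N}, the left-hand side gives
$$\int_0^1b^{-4/\kappa}b^{1+4/\kappa}db\int_0^\infty\hat\E_s[w_sF(\hat K,\hg_s)]\,ds=\frac12\int_0^\infty\hat\E_s[w_sF(\hat K,\hg_s)]\,ds.$$
Replace $F$ by $F/\hcap$ to obtain the theorem, with $c=1/c_0$.
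\end{proof}

\section{Force points inserted at a random time}

In this section $\kappa\geq8$, and we keep only the two inserted force points. Let $Z$ drive an $\SLE_\hk(-\frac\hk2,\frac{3\hk}2)$ from $(0;0^-,0^+)$. By (A), its trace is transient and does not return to $\R$. Let $\W$ be the law of $\sqrt\hk B$. Let $\W_s$ be the law of $\sqrt\hk B$ up to time $s$, followed by an independent copy of $Z$. For an interval $I$, put $\W_I=\int_I\W_s\,ds$.

\subsection{Likelihood ratios}

Take a driving function $U$, a time $s$, and $y=(y_-,y_+)\in(0,\infty)^2$. Let $f_t$, $t\geq s$, be the Loewner flow started at time $s$. Put $x_\pm=U_s\pm y_\pm$ and $Y^\pm_t=|f_t(x_\pm)-U_t|$, and define
$$\Phi_t=f_t'(x_-)^{\frac3\kappa-\frac12}f_t'(x_+)^{\frac3\kappa+\frac32}(Y_t^-)^{-\frac12}(Y_t^+)^{\frac32}(Y_t^-+Y_t^+)^{-\frac6\kappa},\qquad M^{s,y}_t=\Phi_t/\Phi_s .$$
Under $\W$, this is the usual local martingale for force points $x_\pm$ with parameters $-\frac\hk2,\frac{3\hk}2$ \cite{SW}. The weighted process never swallows them, so $M^{s,y}$ is a martingale of mean one. It depends only on the increments of $U$ on $[s,t]$.

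For $Z$ and its own force points, the ratio $\Phi_t/\Phi_r$ makes sense when $0<r\leq t$. We denote its logarithm by $\Lambda(r,t)$. Let $t(u)$ be the time at which $Y^-+Y^+=e^u$. The derivative of $(Y^-+Y^+)^2$ is $4(Y^-+Y^+)^2/(Y^-Y^+)\geq16$, so
\begin{equation}\label{tu}
t(u)\leq e^{2u}/16 .
\end{equation}
Set $L_u=\Lambda(t(-u),t(0))$ for $u>0$, and
$$H=\frac{8\kappa-44}{\kappa^2-64}\in(0,\infty],\qquad\text{so that}\quad1-H=\frac{(\kappa-10)(\kappa+2)}{\kappa^2-64}\quad\text{for }\kappa>8.$$
Thus $H<1$ exactly when $\kappa>10$. The next lemma is proved in Section 7.

\begin{Lem}\label{tech}
The following hold for $Z$.
\begin{enumerate}
\item As $u\to\infty$, $L_u/u\to2H$, a.s.\ if $\kappa>8$ and in probability if $\kappa=8$.
\item If $\kappa=10$, $(L_u-2u)/\sqrt u$ converges in law to a nondegenerate centered Gaussian variable.
\item The germ $\sigma$-field of $Z$ at time $0$ is trivial.
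\item The variable $A=\inf\{\log M_t^{r,(1,1)}-\Lambda(t(0),t):0\leq r\leq1\leq t\}$ is a.s.\ finite.
\end{enumerate}
\end{Lem}

We test for an insertion near $s$ using dyadic times. Put $s_n=2^{-n}\lceil2^ns\rceil$, $y_n=(2^{-n/2},2^{-n/2})$, and
$$S_n(s,\delta)=\sup_{s_n\leq t\leq s+\delta}M_t^{s_n,y_n}.$$
Under $\W_s$, evaluate $M^{s_n,y_n}$ at time $s+t(\frac12\log\delta)$, which is at most $s+\delta$ by \eqref{tu}. By scale invariance, for all large $n$,
\begin{equation}\label{low}
\log S_n(s,\delta)\geq L^{(n)}+A^{(n)}.
\end{equation}
Here $A^{(n)}$ has the law of $A$, and $L^{(n)}$ has the law of $L_u$ with $u=\frac12\log(2^n\delta)$.

\subsection{The singular case}

Call a time $s$ \emph{exceptional} for $U$ if $\limsup_nn^{-2}2^{-n}S_n(s,\delta)=\infty$ for every $\delta>0$. This depends only on the increments of $U$ in an arbitrarily short interval $[s,s+\delta]$.

\begin{Prop}\label{sing}
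Under $\W$ there is a.s.\ no exceptional time. If $8\leq\kappa\leq10$, then $s$ is $\W_s$-a.s.\ exceptional.
\end{Prop}

\begin{proof}
Fix $T$. By Doob's inequality, the $\W$-probability that $\sup_tM_t^{j2^{-n},y_n}>n^22^n$ for some $j\leq T2^n$ is $O(n^{-2})$. The first claim follows from the Borel-Cantelli lemma.

Let $8\leq\kappa\leq10$, so that $H\geq1$, and fix $\delta$. By \eqref{low} and parts 1, 2 of Lemma \ref{tech},
$$\liminf_n\W_s\big(S_n(s,\delta)\geq n^32^n\big)\geq\tfrac12 .$$
So $\limsup_nn^{-2}2^{-n}S_n(s,\delta)=\infty$ with probability at least $\frac12$. As $\delta\searrow0$, these events decrease to the event that $s$ is exceptional. That event belongs to the germ $\sigma$-field of $Z$, so it has probability one.
\end{proof}

\subsection{The absolutely continuous case}

\begin{Prop}\label{ac}
Let $\kappa>10$ and $I=(p,q)$, with $0\leq p<q<T$. On the time interval $[0,T]$, the measures $\W_I$ and $\W$ are equivalent. Under $\ind_I(s)\,ds\,\W_s(dU)$, the conditional law of $s$ given $U^T$ a.s.\ has dimension $1-H$.
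\end{Prop}

\begin{proof}
By scaling, take $T=1$.

1. \emph{Second moment.} Fix $H<H'<1$. By Lemma \ref{tech}, a.s.\ $0\leq L_u\leq2H'u$ for large $u$. Together with \eqref{tu}, this gives
$$R^*:=\sup_{0<r\leq t\leq2}r^{H'}e^{\Lambda(r,t)}<\infty\quad\text{a.s.}$$
For $\eps<1$, let $\pi_\eps$ be the law of $(Y^-_\eps,Y^+_\eps)$ for $Z$. Fix $R>0$, and for an interval $J\subset[0,1]$ define
$$G_{s,y}=\big\{M_1^{s,y}\leq R\,r^{-H'}M^{s,y}_{s+r}\text{ for all }0<r\leq1-s\big\},\qquad
\xi_\eps(J)=\int_Jds\int\pi_\eps(dy)\,M_1^{s,y}\ind_{G_{s,y}} .$$
Under $\pi_\eps(dy)M_1^{s,y}\,\W(dU)$, the path is Brownian up to time $s$ and then continues as $Z_{\eps+\cdot}-Z_\eps$. So its law converges weakly to $\W_s$ as $\eps\to0$. Under the same measure $M_1^{s,y}/M^{s,y}_{s+r}=e^{\Lambda(\eps+r,\eps+1-s)}$, so $G_{s,y}$ has probability at least $p_R:=\P(R^*\leq R)$.

For $s<s'$, we have $M_1^{s,y}\ind_{G_{s,y}}\leq R(s'-s)^{-H'}M^{s,y}_{s'}$. Under $\W$, the variables $M^{s,y}_{s'}$ and $M_1^{s',y'}$ are independent and have mean one. Hence, uniformly in $\eps$,
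\begin{equation}\label{L2}
\W[\xi_\eps(J)^2]\leq R\iint_{J^2}|s'-s|^{-H'}ds\,ds'=C_R|J|^{2-H'} .
\end{equation}
Choose $\eps\to0$ along a sequence such that $\xi_\eps(J)$ converges weakly in $L^2(\W)$ for every dyadic $J$. The limits are nonnegative, additive, and satisfy \eqref{L2}. They define a random measure $\xi$ on $[0,1]$. Testing against nonnegative bounded continuous functions of $U$ gives
\begin{equation}\label{dom}
\W(dU)\,\xi(ds)\leq ds\,\W_s(dU),\qquad\W[\xi([0,1])]\geq p_R .
\end{equation}
Since $p_R\to1$ as $R\to\infty$, we conclude that $\W_{[0,1]}\ll\W$.

\smallskip
2. \emph{Positivity.} Let $\Sigma_I=\{d\W_I/d\W>0\}$. Under $\W_I$, the increments before $p$ are Brownian and independent of the rest. Given the path up to any $q'>q$, the later increments have a law equivalent to the Brownian one, by Girsanov's theorem. So, up to null sets, $\Sigma_I$ depends only on the increments on $[p,q']$. By translation and scaling, $\pi:=\W(\Sigma_I)>0$ does not depend on $I$ or $T$.

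Take $n$ subintervals of $I$ at positive distance from one another. The corresponding events are independent and contained in $\Sigma_I$. Thus $1-\pi\leq(1-\pi)^n$ for all $n$, and $\pi=1$.

\smallskip
3. \emph{Dimension.} By \eqref{L2}, the sum of $\W[\xi(J)^2]$ over dyadic intervals of length $2^{-n}$ is at most $C_R2^{-n(1-H')}$. Let $d<1-H'$. By the Borel-Cantelli lemma, for $\xi$-a.e.\ $s$, the dyadic interval of length $2^{-n}$ containing $s$ has mass at most $2^{-nd}$ for large $n$. So $\xi$ vanishes on sets of dimension less than $d$. Letting $R\to\infty$ in \eqref{dom}, the same holds for the conditional law of $s$. Then let $d\nearrow1-H'$ and $H'\searrow H$.

Conversely, let $H''<H$. By Doob's inequality, the $\W$-expected number of $j\leq2^n$ such that $\sup_{t\leq1}M_t^{j2^{-n},y_n}\geq2^{nH''}$ is $O(2^{n(1-H'')})$. Hence the set
$$\{s<1:S_n(s,1-s)\geq2^{nH''}\text{ for infinitely many }n\}$$
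has dimension at most $1-H''$, $\W$-a.s.\ and therefore $\W_I$-a.s. By \eqref{low} and Lemma \ref{tech}, it contains $s$, $\W_s$-a.s. Let $H''\nearrow H$.
\end{proof}

\section{Geometric consequences}

Let $\Pi=ds\,\hat\P_s(d\hg)$, and let $\hat\zeta$ be the lifetime of $\hg$. By Theorem \ref{exact}, the law of the boundary of $K_t/b_t$, marked at the tip, is equivalent to $\Pi$. When $\kappa\geq8$, the boundary is a crosscut \cite{Z10}. So $\Pi$-a.e.\ curve is simple and stays in $\H$ until it ends on $(-\infty,0)$. Such a crosscut determines its driving function $U$.

\begin{Lem}\label{transfer}
Let $\kappa\geq8$ and $0<p<q<T$. Restrict $\Pi$ to $\{p<s<q,\ \hat\zeta>T\}$, and $\hat\mu$ to $\{\hat\zeta>T\}$.
\begin{enumerate}
\item Let $P_0$ be the law of $\SLE_\hk(\hk-2,-\frac\hk2)$ from $(1;1^-,0)$, stopped at time $p$. Under $\Pi$, the law of $(s,U^T)$ is equivalent to $\ind_{(p,q)}(s)\,ds\,(P_0\oplus\W_{s-p})$. Under $\hat\mu$, the law of $U^T$ is equivalent to $P_0\oplus\W$.
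\item The conditional law of the rest of the curve under $\Pi$, given $(s,U^T)$, is equivalent to its conditional law under $\hat\mu$, given $U^T$.
\end{enumerate}
\end{Lem}

\begin{proof}
1. An $\SLE_\hk(\hk-2)$ aimed at $a$ is an $\SLE_\hk(\hk-2,-4)$ from $(1;1^-,a)$. So the laws being compared differ by drift terms coming from $0$ and $a$, and also from $1^-$ after time $p$. These terms are continuous in time until the curve returns to $\R$. Under the two comparison laws it never returns. The claim follows from Girsanov's theorem.

2. Apply $\hat g_T$. Under $\Pi$, the rest of the curve is an $\SLE_\hk(\underline\rho)$ with total force $0$ on $(V^-_T,V^+_T)$ and $-2$ on $(-\infty,X_T)$. It ends on $(-\infty,X_T)$ and meets $\R$ only at its endpoints. By (B), its law is equivalent to that of $\SLE_\hk(-2)$ from $(U_T;O_T)$, restricted to the event of ending on $(-\infty,X_T)$.

By (E), the latter is a mixture of the laws of $\SLE_\hk(\hk-2)$ from $(U_T;O_T)$ to $a'$, with a positive density in $a'\in(-\infty,X_T)$. The conditional law under $\hat\mu$ is a mixture of the same laws. Its density in $a'$ is also positive, because the proof of 1 applies to each endpoint separately.
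\end{proof}

\begin{proof}[Proof of Theorem \ref{ten}]
\emph{Case $\kappa>10$.} Combine Lemma \ref{transfer} with Proposition \ref{ac}. For rational $0<p<q<T$, the law of $\hg$ under $\Pi$ restricted to $\{p<s<q,\ \hat\zeta>T\}$ is equivalent to $\hat\mu$ restricted to $\{\hat\zeta>T\}$. Since $0<s<\hat\zeta$, summing over $p,q,T$ shows that the law of the boundary is equivalent to $\hat\mu$.

The same statement shows that, given the boundary, $s$ lies in each rational interval $(p,q)$ with $q<\hat\zeta$ with positive probability. On such an interval, the conditional law of $s$ is equivalent to the one in Proposition \ref{ac}. So it has dimension $1-H$.

\smallskip
\emph{Case $8\leq\kappa\leq10$.} By Lemma \ref{transfer} and Proposition \ref{sing}, the time $s$ is $\Pi$-a.e.\ exceptional. On each rational compact subinterval of $(0,\hat\zeta)\setminus\{s\}$, the increments of $U$ are absolutely continuous with respect to $\W$. So $s$ is the only exceptional time in $(0,\hat\zeta)$, and the hull determines the tip.

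On the other hand, an $\SLE_\hk(\underline\rho)$ has no exceptional time at which its trace is in $\H$, again by Girsanov's theorem and Proposition \ref{sing}. This proves singularity.

\smallskip
\emph{Case $4<\kappa<8$.} Now $-2<-\frac\hk2<\frac\hk2-2$. By (A), the parts of $\hg$ before and after $s$ are simple, and the second hits the left side of the first arbitrarily close to $\hg_s$. So the boundary has double points in $\H$, which no $\SLE_\hk(\underline\rho)$ has.

The right side of $\hg$ is never touched. Thus $\hg$ runs through the boundary of $\H\setminus\hat K$ in the order of prime ends, and is determined by $\hat K$. Finally, $s$ is the only time that lies between the two visits of every double point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{markov}]
The pair $(K_t,W_t)$ is a Markov process, and $W_t=g_t(\gamma_t)$. If $\kappa\leq10$, the proof above recovers the tip as a prime end. So $W_t$ is a.s.\ a function of $K_t$ for each $t$, and $(K_t)$ is Markov.

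In general, $W_t$ is determined by $(K_r)_{r\leq t}$, and also by $(K_r)_{r\geq t}$. If these two families are conditionally independent given $K_t$, then $W_t$, and hence $\gamma_t$, is a function of $K_t$. By Theorem \ref{ten}, this fails for $\kappa>10$.
\end{proof}

\section{A technical result}

\begin{proof}[Proof of Lemma \ref{tech}]
Let $\Theta_u=Y^-/(Y^-+Y^+)$, evaluated at time $t(u)$. We have $du=2\,dt/(Y^-Y^+)$, and It\^o's formula gives
$$d\Theta=\tfrac\hk4\big(\alpha(1-\Theta)-\beta\Theta\big)du+\sqrt{\tfrac\hk2\Theta(1-\Theta)}\,dB_u,\qquad\alpha=\tfrac\kappa4-1,\quad\beta=\tfrac\kappa4+3 .$$
By scale invariance, $(\Theta_u)_{u\in\R}$ is stationary. It is a positive recurrent diffusion on $(0,1)$ with invariant law $\mathrm{Beta}(\alpha,\beta)$. In particular, its tail $\sigma$-field at $-\infty$ is trivial. Since $Z$ up to time $t(u)$ is a function of $(\Theta_v)_{v\leq u}$, this proves 3.

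By Loewner's equation, the logarithmic derivatives of $f'(x_-)$ and $f'(x_+)$ with respect to $u$ are $-(1-\Theta)/\Theta$ and $-\Theta/(1-\Theta)$. Hence
\begin{equation}\label{logPhi}
d\log\Phi=\Big[\Big(\frac12-\frac3\kappa\Big)\frac{1-\Theta}\Theta-\Big(\frac32+\frac3\kappa\Big)\frac\Theta{1-\Theta}+1-\frac6\kappa\Big]du-\frac12\,d\log\Theta+\frac32\,d\log(1-\Theta).
\end{equation}
Under the Beta law,
$$\E\Big[\frac{1-\Theta}\Theta\Big]=\frac\beta{\alpha-1}=\frac{\kappa+12}{\kappa-8},\qquad\E\Big[\frac\Theta{1-\Theta}\Big]=\frac\alpha{\beta-1}=\frac{\kappa-4}{\kappa+8},$$
the first mean being infinite when $\kappa=8$. So the bracket in \eqref{logPhi} has mean
$$\frac{(\kappa-6)(\kappa+12)}{2\kappa(\kappa-8)}-\frac{3(\kappa+2)(\kappa-4)}{2\kappa(\kappa+8)}+\frac{\kappa-6}\kappa=\frac{16\kappa-88}{\kappa^2-64}=2H .$$
The last two terms of \eqref{logPhi} contribute a tight amount to $L_u$. The ergodic theorem now gives the convergence in 1, in probability.

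Assume $\kappa>8$. We have
\begin{align*}
d\log\Theta&=\frac\hk4\Big((\alpha-1)\frac{1-\Theta}\Theta-\beta\Big)du+\sqrt{\frac{\hk(1-\Theta)}{2\Theta}}\,dB_u,\\
d\log(1-\Theta)&=\frac\hk4\Big((\beta-1)\frac\Theta{1-\Theta}-\alpha\Big)du-\sqrt{\frac{\hk\Theta}{2(1-\Theta)}}\,dB_u .
\end{align*}
The drifts are integrable and the diffusion coefficients are square integrable. So the suprema of $|\log\Theta|$ and $|\log(1-\Theta)|$ over a unit interval are integrable. By stationarity, both logarithms are a.s.\ $o(|u|)$. This gives the a.s.\ convergence in 1.

Use these two equations to eliminate $(1-\Theta)/\Theta$ and $\Theta/(1-\Theta)$ from \eqref{logPhi}. Up to a tight remainder, we get
$$L_u-2Hu=\int_{-u}^0\Big(c_1\sqrt{\frac{1-\Theta_v}{\Theta_v}}+c_2\sqrt{\frac{\Theta_v}{1-\Theta_v}}\Big)dB_v,$$
where $c_1\neq0$ because $\kappa\neq6$. The integrand is stationary, ergodic, square integrable and not identically zero. The martingale central limit theorem gives 2.

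It remains to prove 4. By continuity, $M_1^{r,(1,1)}$ is bounded below for $r\in[0,1]$. At time $1$, the force points of all these martingales, and those of $Z$, lie in two compact intervals $J_-\subset(-\infty,Z_1)$ and $J_+\subset(Z_1,\infty)$. Let $f_t$ be the flow started at time $1$. Its trace is transient and does not return to $\R$, so it stays at a positive distance from $J_\pm$.

By reflection, all the maps $f_t$ are therefore univalent on fixed neighbourhoods of $J_\pm$, where they omit the value $Z_t$. By Koebe's distortion theorem, $f_t'$ varies by a bounded factor on each $J_\pm$, uniformly in $t$. By the one-quarter theorem, the length of $f_t(J_\pm)$ is at most a bounded multiple of its distance to $Z_t$. So $Y_t^-$, $Y_t^+$ and their sum also vary by bounded factors when the force points move within $J_\pm$.

Thus $\log(M_t^{r,(1,1)}/M_1^{r,(1,1)})-\Lambda(1,t)$ is a.s.\ bounded over $0\leq r\leq1\leq t$. Since $\Lambda(t(0),1)$ is finite, 4 follows.
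\end{proof}

\end{document}
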